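\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\bA}{\mathbf A}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title{The free energy of the ideal anyon gas near bosonic statistics}
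\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this work we determine the free energy of the homogeneous gas of ideal anyons at positive temperature, to first order in the statistics parameter $\alpha$. The thermodynamic limit is taken before $\alpha\to0$. At density $\rho$ and above the temperature $T_c=4\pi\rho/\log(1/\alpha)$, the free energy per unit area exceeds that of the ideal Bose gas by $4\pi\alpha\rho^2$, as predicted by perturbation theory in 1991. Below $T_c$ this prediction fails. The correction is then the minimum of a Chern--Simons--Schr\"odinger functional, in which a quasi-condensate moves in its own magnetic field and in that of the thermal cloud. As a function of $T/T_c$, the limiting correction has a corner at $1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

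In this work we study the equation of state of anyons, identical particles in the plane whose wave function acquires the phase $e^{i\pi\alpha}$ under an exchange. For non-integer $\alpha$ this is a genuine many-body problem even when no forces act. The second virial coefficient is explicit \cite{ASWZ}, but beyond it the thermodynamics rests on formal expansions and numerics; see the reviews \cite{Kh,Lu}. We compute the free energy to first order at the bosonic end, in the thermodynamic limit and on both sides of a critical temperature.

Our starting point is an idea of Ataei, Lundholm and Girardot \cite{ALG}. They absorb the singular part of the statistical interaction into a Jastrow factor of such short range that the norm and density of the state are unaffected. What remains is a scattering energy $2\pi\alpha$, which does not depend on that range. They use this to evaluate the energy of a trapped condensate of bounded total flux at zero temperature. We use it for a mixed state of infinite total flux, and for a lower as well as an upper bound.

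The rest of this section contains the main theorem and a discussion of its background and proof. Section~\ref{sec:two} isolates the two-body input, and Section~\ref{sec:many} treats the many-body problem. General estimates and the analysis of the effective functional are collected in the appendix.

\subsection{Mathematical main result}

We set $\hbar=k_B=1$ and give the particles mass $1/2$. For $x\in\R^2$ and $r>0$, let
\[
\kappa(x)=\frac{x^\perp}{|x|^2},\qquad \kappa_r(x)=\frac{x^\perp}{\max(|x|,r)^2},\qquad \delta_r=\frac{\1_{B(0,r)}}{\pi r^2},
\]
so that $\curl\kappa_r=2\pi\delta_r$. We write $D_A=-i\nabla+A$. For $0<\alpha\le1/2$, the Hamiltonian $H_N$ of $N$ ideal anyons in $\Lambda=[0,L]^2$ is defined by the form
\begin{equation}\label{form}
\mathfrak q[\Psi]=\sum_{j=1}^N\int_{\Lambda^N}|(-i\nabla_j+\cA_j)\Psi|^2,\qquad \cA_j=\alpha\sum_{k\ne j}\kappa(x_j-x_k).
\end{equation}
Its domain consists of the symmetric $\Psi$ in $H^1$ (Neumann) or $H^1_0$ (Dirichlet) with $\Psi/|x_j-x_k|\in L^2$ for $j\neq k$. This is the usual Friedrichs realization; see Appendix~\ref{app:form}. Let $\sF_N(L)=-T\log\tr e^{-H_N/T}$ and
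\[
f^+=\limsup L^{-2}\sF_N^{\rm Dir}(L),\qquad f^-=\liminf L^{-2}\sF_N^{\rm Neu}(L)\qquad(L\to\infty,\ N/L^2\to\rho).
\]
Then $f^-\le f^+$. We denote by $f_0$ the free energy per unit area of the ideal Bose gas at the same $T$ and $\rho$, and we put
\[
T_c=\frac{4\pi\rho}{\log(1/\alpha)}.
\]

The effective model lives on squares $Q_M=(0,M)^2$. For $t\in[0,1]$ and $u\in H^1(Q_M)$, define
\begin{equation}\label{css}
\cE_{t,M}[u]=\int_{Q_M}\bigl|D_{\bA[t+|u|^2]}u\bigr|^2+2\pi\int_{Q_M}\bigl(|u|^4+4t|u|^2+2t^2\bigr),\qquad \bA[\varrho]=\kappa*(\varrho\1_{Q_M}).
\end{equation}
Here $t$ is the thermal fraction and $u$ is the quasi-condensate. Finally, let
\[
e_t(\varsigma)=\inf\bigl\{M^{-2}\cE_{t,M}[u]: M>0,\ u\in H^1_0(Q_M),\ \|u\|_2^2=\varsigma M^2\bigr\},\qquad \cF(s)=e_{1-s}(s).
\]

\begin{theorem}\label{thm}
Consider a sequence of parameters $(\alpha,T,\rho)$ such that
\[
\alpha\to0,\qquad\liminf\rho/T>0,\qquad T/T_c\to\theta\in(0,\infty].
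\]
Then, with $s=\max(1-\theta,0)$,
\begin{equation}\label{main}
f^\pm=f_0+\alpha\rho^2\bigl(\cF(s)+o(1)\bigr).
\end{equation}
\end{theorem}

\begin{proposition}\label{prop:F}
There is a constant $C$ such that, for $0\le s<1$,
\[
4\pi+2\pi s(1-s)\le\cF(s)\le4\pi+2\pi s+Cs^2 .
\]
\end{proposition}

In particular,
\[
\lim\frac{f^\pm-f_0}{\alpha\rho^2}\ \begin{cases}
=4\pi&\text{at fixed $T$ and $\rho$, and whenever }\theta\ge1,\\
>4\pi&\text{for every }0<\theta<1,\\
=4\pi+2\pi(1-\theta)+O((1-\theta)^2)&\text{as }\theta\uparrow1 .
\end{cases}
\]

\begin{remark}[The Bose cusp]
Complex conjugation maps $\alpha$ to $-\alpha$. At fixed $T$ and $\rho$ we therefore obtain $f^\pm=f_0+4\pi|\alpha|\rho^2+o(\alpha)$, so the free energy is not differentiable at bosonic statistics.
\end{remark}

\begin{remark}[Comparison with interacting bosons]
For the dilute two-dimensional Bose gas with effective coupling $2\pi\alpha$, the correction is $2\pi\alpha\rho^2(2-s^2)$, with the same $T_c$ to leading order \cite{DMS,MS}. It is continuously differentiable in $T/T_c$ and drops below $T_c$. The anyonic correction has a corner and rises instead. The reason is that each condensed particle must pay at least the lowest Landau energy $2\pi\alpha\rho$ of the statistical field.
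\end{remark}

\begin{remark}[Scope]
The theorem does not cover $T/T_c\to0$ or $\rho/T\to0$, and it gives no rate. The corner is a property of the limit $\alpha\to0$. We make no claim about long-range order or about a phase transition at fixed $\alpha$.
\end{remark}

\subsection{Discussion: origins and earlier work}

The correction $4\pi|\alpha|\rho^2$ was obtained by formal perturbation theory in \cite{CMO,Sen}, and the second order in \cite{DO}. It was later observed that these equations of state break down at low temperature or high density \cite{VRH}. Theorem~\ref{thm} proves the first-order formula, locates its breakdown at $T_c$, and identifies what replaces it.

The rigorous results closest to ours concern zero temperature. Lundholm and Seiringer \cite{LSe}, building on \cite{LSo}, bounded the ground-state energy per unit area of the ideal gas above and below by multiples of $\alpha\rho^2$. For extended anyons of bounded total flux, the average-field functional was derived in \cite{LR,Vi}, and its homogeneous limit was studied in \cite{CLR}. The contact term was identified in \cite{ALG} as an upper bound, and Lee and Triay \cite{LT} derived the corresponding dynamics for exponentially small radii. The case $t=0$ of \eqref{css} is the functional whose vortex crystal is studied numerically in \cite{KL}.

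At positive temperature, diamagnetism \cite{Si} gives $f^-\ge f_0$. We know of no earlier rigorous determination of the order of $f^\pm-f_0$, with or without the constant. For bosons with a short-range potential the analogous problem was solved in \cite{DMS,MS}; see also \cite{HJ}. Those proofs do not treat a long-range gauge interaction.

\subsection{Discussion: method}

The correction in \eqref{main} is almost a factor $\alpha$ smaller than the kinetic energy and the entropy. Bounding the current by the kinetic energy would leave errors of order $\sqrt\alpha$. The proof has four ingredients.

\begin{itemize}
\item {\bf scattering:} The Jastrow factor of \cite{ALG} gives the upper bound, and its scattering energy gives a lower bound in tiny disks around the particles, in the manner of Dyson \cite{Dy}. As in \cite{LSS}, this must not consume the kinetic energy of the low momenta.
\item {\bf diamagnetism:} Since the inequality of \cite{Si} holds for \emph{every} gauge field, the current is controlled by the \emph{excess} free energy (Lemma~\ref{lem:lip}).
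\item {\bf average field:} We replace $\cA$ by a classical field through a coarse measurement of the density. The measurement refines itself where the gas is dense, which avoids three-body terms.
\item {\bf condensate:} The positions of ideal bosons form a Poisson process with a Gaussian amplitude \cite{Mac}; see \cite{DNR} for random-field descriptions of interacting gases. Talagrand's inequality \cite{Ta} then writes the amplitude of the anyon gas as a Gaussian field plus a shift, in the spirit of \cite{BG}. The shift is the quasi-condensate.
\end{itemize}

\section{The two-body problem}\label{sec:two}

\subsection{The scattering energy}

In \cite{ALG} the radial problem around a point flux is solved by $|x|^\alpha$, with energy $2\pi\alpha$ in a disk of any size. We need this as an inequality for arbitrary functions.

\begin{lemma}\label{lem:scat}
Let $B=B(0,b)$ and $A=\alpha\kappa+\nabla\omega$, with $\omega$ smooth in $B$. If $\psi\in H^1(B)$ and $\psi/|x|\in L^2(B)$, then
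\[
\int_B|D_A\psi|^2\ge\max\Bigl\{2\pi\alpha\fint_B|\psi|^2,\ \alpha^2\int_B\frac{|\psi|^2}{|x|^2}\Bigr\}.
\]
\end{lemma}

\begin{proof}
Gauge away $\omega$ and expand in angular modes $\psi_n(r)$. The energy is
\[
2\pi\sum_n\int_0^b\bigl(|\psi_n'|^2+(n+\alpha)^2r^{-2}|\psi_n|^2\bigr)r\,dr,
\]
and $|n+\alpha|\ge\alpha$, which gives the second bound. The integrand is at least $\alpha\,|(|\psi_n|^2)'|$, and $\liminf_{r\to0}|\psi_n(r)|=0$. Hence the energy is at least $2\pi\alpha\sum_n|\psi_n(r)|^2$ for every $r<b$. Average over $r$ with the weight $2r/b^2$.
\end{proof}

\subsection{The Jastrow factor}

Let $J=\prod_{j<k}J_b(x_j-x_k)$, where
\[
J_b(x)=(|x|/b)^\alpha e^{\alpha(1-|x|^2/b^2)/2}\quad\text{for }|x|\le b,\qquad J_b(x)=1\quad\text{otherwise}.
\]
This is the quotient of the supersymmetric solutions for a point flux and for a flux of radius $b$; see \cite{Mas,ALG}. We have $0\le J\le1$. Put $\cA^b_j=\alpha\sum_{k\ne j}\kappa_b(x_j-x_k)$.

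\begin{lemma}\label{lem:jas}
If $\Phi\in H_0^1(\Lambda^N)$ is symmetric, then $J\Phi$ lies in the Dirichlet form domain and
\[
\mathfrak q[J\Phi]\le\sum_j\int|(-i\nabla_j+\cA^b_j)\Phi|^2+2\pi\alpha\sum_{j\ne k}\int\delta_b(x_j-x_k)|\Phi|^2 .
\]
\end{lemma}

\begin{proof}
Let $P_A^\pm=(D_A)_1\pm i(D_A)_2$. For compactly supported $\psi$,
\begin{equation}\label{pauli}
\int|P^\pm_A\psi|^2=\int|D_A\psi|^2\pm\int(\curl A)|\psi|^2 .
\end{equation}
Since $\nabla^\perp\log J_b=\alpha(\kappa-\kappa_b)$, we have $P^+_{\cA_j}J\Phi=JP^+_{\cA^b_j}\Phi$ in the variable $x_j$. If $\Phi$ is smooth and supported away from the boundary and the diagonals, the claim follows from \eqref{pauli} and $J\le1$. Such functions are dense in $H^1_0$, because the diagonals have codimension two, and $\mathfrak q$ is closed.
\end{proof}

\section{The many-body problem}\label{sec:many}

\subsection{The excess free energy}

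By scaling we take $T=1$. Throughout, $\alpha$ is small, $\lesssim$ hides constants independent of $\alpha$, and
\[
\lambda=\log(1/\alpha),\qquad\ell=(\alpha\rho)^{-1/2},\qquad t=1-s,\qquad\alpha^{-2}\le L\le2\alpha^{-2},\qquad\sE=\alpha\rho^2L^2 .
\]
The hypotheses give $1\lesssim\rho\lesssim\lambda$. Errors of size $O(L)$ are $o(\sE)$.

The ideal Bose gas with chemical potential $-m$ has density and pressure
\[
\rho_m=\sum_{k\ge1}\frac{e^{-km}}{4\pi k}=-\frac{\log(1-e^{-m})}{4\pi},\qquad\mathsf p_m=\sum_{k\ge1}\frac{e^{-km}}{4\pi k^2},
\]
and $f_0(\rho_m)=-\mathsf p_m-m\rho_m$, $f_0'(\rho_m)=-m$. Define $m_0$ by $\rho_{m_0}=\rho$, and fix
\[
m=\max(m_0,\alpha),\qquad\bar m=\max(m_0,\alpha\lambda^{3/2}).
\]
Both $\rho_m/\rho$ and $\rho_{\bar m}/\rho$ tend to $t$. If $\bar m>m_0$, and in particular if $s>0$, then $\rho\gtrsim\lambda$.

For a bounded field $A$, let $H_A=D_A^*D_A$ on $\Lambda$ with Neumann conditions, and let
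\[
\gamma_A=(e^{H_A+m}-1)^{-1},\qquad\log\Xi_A=\sum_{k\ge1}k^{-1}e^{-km}\tr e^{-kH_A}.
\]
We have $L^2/(4\pi k)\le\tr e^{-kH_0}\le(1+L/\sqrt{4\pi k})^2$ and $m(\rho-\rho_m)=o(\alpha\rho^2)$. Therefore
\begin{equation}\label{xi0}
\log\Xi_0+m\rho L^2=-L^2f_0(\rho)+o(\sE).
\end{equation}

Let $\Gamma$ be a state on the bosonic Fock space over $L^2(\Lambda)$, with entropy $S(\Gamma)$ and expectation $\av\cdot$. A \emph{gauge field} $a=(a_j)$ is a permutation-covariant family of vector fields that depend on all the positions. It is either $\cA$ or bounded in each $N$-particle sector. A one-body field $A$ corresponds to $a_j=A(x_j)$. Let $\cT_a(\Gamma)$ be the expectation of the form \eqref{form} with $a$ in place of $\cA$, and let
\[
\cD_a(\Gamma)=\cT_a(\Gamma)+m\av N-S(\Gamma)+\log\Xi_0 .
\]

\begin{lemma}\label{lem:lip}
We have $\cD_a(\Gamma)\ge0$. If $a$ and $a'$ are bounded in each sector, then
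\[
\cD_{a+a'}(\Gamma)^{1/2}\le\cD_a(\Gamma)^{1/2}+\Bigl\langle\sum_j|a_j'|^2\Bigr\rangle^{1/2}.
\]
\end{lemma}

\begin{proof}
Positivity follows from the Gibbs variational principle and Lemma~\ref{lem:dia}. Thus $\tau\mapsto\cD_{a+\tau a'}(\Gamma)$ is a nonnegative quadratic polynomial with leading coefficient $\av{\sum_j|a'_j|^2}$. Its discriminant is nonpositive, which is the claim.
\end{proof}

\subsection{The Jastrow trial state}

\begin{proposition}\label{prop:up}
We have $f^+\le f_0+\alpha\rho^2(\cF(s)+o(1))$.
\end{proposition}

\begin{proof}
Take $L=\alpha^{-2}$ and $b=\alpha^{20}$. Given $\eta>0$, choose $M$ and $\phi\in C_c^\infty(Q_M)$ with $\|\phi\|_2^2=M^2$ and $M^{-2}\cE_{t,M}[\sqrt s\,\phi]\le\cF(s)+\eta$. Constants may depend on $\phi$. Place in $\Lambda$ as many cells $C=x_C+\ell Q_M$ of a grid as fit, and let $U=\sum_C|\phi((\cdot-x_C)/\ell)|^2$.

\emph{Step 1: a self-consistent field.} For continuous $A$, let $H_A^D$ be the Dirichlet operator, let $\gamma=(e^{H_A^D+\bar m}-1)^{-1}$, and let $\varrho$ be the density of $\gamma$. By diamagnetism, $\varrho\le\rho_{\bar m}\le\rho$. Choose $\varsigma\in[0,2]$ so that $n=\varrho+\varsigma\rho U$ has integral $\rho L^2$.

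The map $A\mapsto\alpha\kappa_b*n$ takes values in the compact convex subset of $C(\Lambda)$ formed by the fields $\alpha\kappa_b*n'$ with $0\le n'\le(1+2\|\phi\|_\infty^2)\rho\1_\Lambda$. It is continuous, since $H_A^D$ is norm-resolvent continuous and $\tr e^{-H_A^D/2}$ is uniformly bounded. Schauder's theorem gives a fixed point $A=\alpha\kappa_b*n$, which we use from now on. Note that $|\curl A|\lesssim\alpha\rho$.

\emph{Step 2: the thermal cloud.} Let $\Xi$ be the partition function of $\mathrm d\Gamma(H^D_A+\bar m)$. Summing Lemma~\ref{lem:heat} over $k$ gives
\[
0\le\rho_{\bar m}L^2-\tr\gamma\lesssim L\bar m^{-1/2}+L^2\alpha^2\rho^2\bar m^{-2},\qquad L^2\mathsf p_{\bar m}-\log\Xi\lesssim L+L^2\alpha^2\rho^2\bar m^{-1}.
\]
The difference $f_0(\rho_{\bar m})-f_0(\rho)$ vanishes if $\bar m=m_0$, and is otherwise at most $\bar m/4\pi=o(\alpha\rho^2)$. Hence
\begin{equation}\label{up1}
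-\log\Xi-\bar m\tr\gamma\le L^2f_0(\rho)+o(\sE).
\end{equation}
The first bound also gives $\varsigma\to s$ and $\|n-\rho(t+sU)\|_{L^1(\Lambda)}=o(\rho L^2)$.

\emph{Step 3: the condensate.} In each cell,
\[
\ell A(x_C+\ell\,\cdot)=\bA[t+s|\phi|^2]+e_C+\nabla\omega_C,
\]
where $e_C$ is generated by the difference of the two magnetic fields. That difference is bounded, and its $L^1$ norm tends to zero on average over the cells. The same therefore holds for $\|e_C\|_\infty$. Put $Z=\sqrt{\varsigma\rho}\sum_C(e^{-i\omega_C}\phi)((\cdot-x_C)/\ell)$. Then
\begin{equation}\label{up2}
\|D_AZ\|_2^2+2\pi\alpha\int\bigl(|Z|^4+4\varrho|Z|^2+2\varrho^2\bigr)\le\sE\bigl(\cF(s)+\eta+o(1)\bigr).
\end{equation}

Let $\Gamma_0$ be the Gibbs state of $\mathrm d\Gamma(H_A^D+\bar m)$ displaced by the Weyl operator of $Z$. It is the average of the coherent states with amplitude $u=Y+Z$, where $Y$ is Gaussian with covariance $\gamma$. Given $u$, the positions are Poisson with intensity $|u|^2$, and $\E|u|^2=n$. The displacement preserves entropy, so
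\[
\cT_A(\Gamma_0)-S(\Gamma_0)=-\log\Xi-\bar m\tr\gamma+\|D_AZ\|_2^2 .
\]
By \eqref{xi0}, \eqref{up1} and \eqref{up2}, $\cD_A(\Gamma_0)\lesssim\sE$. By Young's inequality and Wick's rule,
\[
\Bigl\langle\sum_{j\ne k}\delta_b(x_j-x_k)\Bigr\rangle\le\E\int|u|^4=\int\bigl(|Z|^4+4\varrho|Z|^2+2\varrho^2\bigr).
\]

\emph{Step 4: fluctuations of the gauge field.} The Poisson property and the fixed point equation give
\[
\Bigl\langle\sum_j|\cA^b_j-A(x_j)|^2\Bigr\rangle=\alpha^2\,\E\int|u|^2\Bigl(\bigl|\kappa_b*(|u|^2-n)\bigr|^2+|\kappa_b|^2*|u|^2\Bigr).
\]
For real $g$, the variance of $\int g|u|^2$ is $\tr(g\gamma g\gamma)+2\langle gZ,\gamma gZ\rangle\le2\bar m^{-1}\int g^2n$. Moreover, $\int_{|x|<2L}|\kappa_b|^2\lesssim\lambda$. The moments of a Gaussian polynomial of degree two are comparable, so the right side is $\lesssim\alpha^2\rho^2\lambda L^2/\bar m=o(\sE)$. Lemma~\ref{lem:lip} now yields $\cT_{\cA^b}(\Gamma_0)\le\cT_A(\Gamma_0)+o(\sE)$.

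\emph{Step 5: the Jastrow factor.} Put $\zeta=\tr J\Gamma_0J$ and $\Gamma=J\Gamma_0J/\zeta$. The number $1-\zeta$ is at most the expected number of pairs closer than $b$, which is $\lesssim b^2\rho^2L^2\le\alpha^{35}$. The ordered eigenvalues $w_i'$ of $J\Gamma_0J$ and $w_i$ of $\Gamma_0$ satisfy $w_i'\le w_i$. Hence
\[
S(\Gamma)\ge\log\zeta+\sum_iw_i'\log\frac1{w_i}\ge\log\zeta+S(\Gamma_0)-(1-\zeta)^{1/2}\Bigl(\sum_iw_i\log^2w_i\Bigr)^{1/2}.
\]
The last sum is $\lesssim L^4$, since $\mathrm d\Gamma(H_A^D+\bar m)+\log\Xi$ has mean and variance $\lesssim L^2$ in its Gibbs state. Thus $S(\Gamma)\ge S(\Gamma_0)-1$. Since $\cT_A(\Gamma_0)\lesssim L^2$, Lemma~\ref{lem:jas} and the previous steps give
\[
\cT_\cA(\Gamma)-S(\Gamma)\le L^2f_0+\sE\bigl(\cF(s)+\eta+o(1)\bigr),\qquad\av N_\Gamma=\rho L^2\bigl(1+O(\alpha^{17})\bigr).
\]

\emph{Step 6: the thermodynamic limit.} Let $(p_n)$ be the law of $N$ in $\Gamma$. Its entropy is $O(\lambda)$, so
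\[
\sum_np_n\sF_n^{\rm Dir}(L)\le\cT_\cA(\Gamma)-S(\Gamma)+O(\lambda).
\]
We make the mean exactly $\rho L^2$ by giving a weight $O(\alpha^{17})$ to $n=0$ or to $n=\lceil2\rho L^2\rceil$. This costs $O(1)$, because placing the particles in separate squares shows $\sF^{\rm Dir}_n(L)\lesssim n^2/L^2$.

Particles in disjoint squares decouple after a gauge transformation \cite[Lemma 3.1]{LSe}, so $\sF^{\rm Dir}$ is subadditive. Tile a large box by copies of $\Lambda$ and fill them in the proportions $p_n$, or in those of a two-point law with the same mean and almost the same or lower free energy. Rounding affects a vanishing fraction of the copies. We obtain $L^2f^+\le\sum_np_n\sF^{\rm Dir}_n(L)$. Finally, let $\eta\to0$.
\end{proof}

\subsection{Reduction of the lower bound to one box}

Cut a large Neumann box into $I$ squares of side $L\in[\alpha^{-2},2\alpha^{-2}]$. Neumann bracketing decouples them after a gauge transformation \cite[Lemma 4.2]{LSe}. There are $\binom{N+I-1}{I-1}\le e^{CI\lambda}$ ways of distributing the particles. Taking the best one, we find a probability $(p_n)$ with mean $\rho L^2+O(1)$ such that
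\[
L^2f^-\ge\sum_np_n\sF_n^{\rm Neu}(L)-C\lambda .
\]
Let $\Gamma$ be the corresponding mixture of canonical Gibbs states. We abbreviate $\cT=\cT_\cA(\Gamma)$ and $\cD=\cD_\cA(\Gamma)$. By \eqref{xi0} and Proposition~\ref{prop:up}, $\cD\lesssim\sE$. Lemma~\ref{lem:dia} with weight $1/2$ gives $\frac12\cT+m\av N-S(\Gamma)\ge-CL^2$, and hence $\cT\lesssim L^2$. By Lemma~\ref{lem:excl}, $\av{N^2}\lesssim\alpha^{-9}$.

Now move the weight of all $n>N_*:=\alpha^{-20}$ to $n=0$. Since $\sF_n^{\rm Neu}\ge-mn-\log\Xi_0$, this costs $O(1)$. We may therefore assume
\begin{equation}\label{apriori}
N\le N_*,\quad\av N=\rho L^2+O(1),\quad\cT\lesssim L^2,\quad\cD\lesssim\sE,\quad L^2(f^--f_0)\ge\cD-o(\sE).
\end{equation}
It remains to prove $\cD\ge\sE(\cF(s)-o(1))$. By Lemma~\ref{lem:hardy}, the non-magnetic kinetic energy satisfies $\cT_0(\Gamma)\lesssim N_*^4L^2\lesssim\alpha^{-84}$.

\subsection{The contact term}

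From now on $\vartheta=\alpha^{100}$ and $b=\alpha^K$. By Lemma~\ref{lem:thin}, we can fix $K\ge100$ so large that every set of area at most $\pi N_*b^2$ is $(A,\vartheta)$-thin whenever $\|A\|_\infty\le\alpha^{-23}$.

The \emph{holes} of particle $j$ are the set $\Omega_j=\bigcup_{k\ne j}B(x_k,b)$. Split $\cT_a=\cT_a^\inn+\cT_a^\out$ according to whether $x_j\in\Omega_j$ in the $j$th term, and write $\cT^\inn=\cT_\cA^\inn(\Gamma)$. For states $\Gamma'$ with $N\le N_*$, put
\[
\cD_a^\out(\Gamma')=\cT_a^\out(\Gamma')+\vartheta\cT_0^\inn(\Gamma')+m\av N-S(\Gamma')+\log\Xi_0+1 .
\]
Apply Lemma~\ref{lem:dia} with weight $\vartheta$ and zero field in the holes, and then Lemma~\ref{lem:thin} with $A=0$. This shows that $\cD_a^\out\ge0$ for every $a$. Consequently \emph{Lemma~\ref{lem:lip} holds for $\cD^\out$}, with $a'_j$ counted only outside the holes. Note that $\cA$ is bounded there. We also have
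\begin{equation}\label{split}
\cD=\cT^\inn+\cD_\cA^\out(\Gamma)+O(1),\qquad\text{and so}\qquad\cT^\inn\lesssim\sE .
\end{equation}

Divide $\Lambda$ into squares $Q$ of side $b_2\approx\lambda^{-1}$, and these into squares $q$ of side $b_1\approx\lambda^{-12}$. Let $q^\circ$ be the part of $q$ at distance more than $b$ from $\partial q$. Let $E_Q$ be the event that $Q$ contains exactly two particles and that both lie in the same $q^\circ$. Define
\[
W=2b_1^{-2}\sum_Q\1_{E_Q}.
\]

\begin{lemma}\label{lem:W}
We have $2\pi\alpha\av W\le\cT^\inn+o(\sE)$.
\end{lemma}

\begin{proof}
Fix $j$ and the positions of the other particles. Call $x_k$ admissible if it lies in some $q^\circ$ and is the only one of these particles in its square $Q$. Let $\Omega_j'$ be the union of the squares $q$ that contain an admissible point, and let $\cT'$ be the part of $\cT$ with $x_j\in\Omega_j'$.

The set $\Omega_j'$ has area $\lesssim\lambda^{-22}$ in every unit square, so it is $(0,\lambda^{-2})$-thin. Lemmas~\ref{lem:dia} and~\ref{lem:thin}, with weight $\lambda^{-2}$ on $\Omega_j'$, give
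\[
(1-\lambda^{-2})\cT'\le\cD+2\lambda^{-6}\av N+C\lambda^{-2}L^2\lesssim\lambda^{-2}L^2 .
\]
The disks $B(x_k,b)$ around admissible points are disjoint and contain no other flux, so Lemma~\ref{lem:scat} applies in each. Use Lemma~\ref{lem:poin} for $|\Psi|$ to pass from each disk to its square $q$, and sum by Minkowski's inequality. On $E_Q$ each of the two particles is admissible for the other, so
\[
\av W^{1/2}\le\bigl(\cT^\inn/2\pi\alpha\bigr)^{1/2}+C(\lambda\cT')^{1/2}.
\]
The last term is $o(L)$, and the claim follows from \eqref{split}.
\end{proof}

Below $T_c$ we also need to control close pairs on every scale. Let
\[
U_r=r^{-2}\,\#\{(j,k):j\ne k,\ |x_j-x_k|\le r\}.
\]

\begin{lemma}\label{lem:U}
If $s>0$, then $\av{U_r}\lesssim\rho^2L^2$ uniformly in $r>0$.
\end{lemma}

\begin{proof}
For a square $P$ containing $n_P$ particles, put $V(P)=n_P(n_P-1)/|P|$. We claim that, for $P_0\subset\Lambda$ of side at most $4$,
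\begin{equation}\label{local}
\av{V(P_0)}\lesssim\alpha^{-1}\cT^\inn(P_0)+\lambda\cT(P_0),
\end{equation}
where the argument $P_0$ restricts the $j$th term to $x_j\in P_0$.

Subdivide $P_0$ dyadically until the side is at most $b/2$, and call the resulting squares atoms. If an atom contains two or more particles, all of them are in their holes. Lemma~\ref{lem:excl} therefore gives $\alpha\av{\sum_{\rm atoms}V}\lesssim\cT^\inn(P_0)$.

Next, starting again from $P_0$, subdivide only those squares that contain at least five particles and are not atoms. Call the final squares leaves; compare \cite{LSo}. By Cauchy--Schwarz, $V(P_0)\le\sum_{\rm leaves}n_P^2/|P|$. The parent of any leaf contains a leaf $P'$ with $n_{P'}\ge2$, found by always passing to the fullest child. The sum of $1/|P|$ over the children of the ancestors of $P'$ is $\lesssim1/|P'|$. The leaves with one particle can thus be charged to the others, and $V(P_0)\lesssim\sum_{\rm leaves}V$.

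Write the last sum as $\sum_jn^j_P/|P|$, where $P$ is the leaf containing $x_j$ and $n_P^j$ counts the other particles in it. As $x_j$ varies, $P$ runs through a partition of $P_0$ determined by the other particles, and $n^j_P\le3$ unless $P$ is an atom. In each non-atomic $P$, apply Lemma~\ref{lem:poin} to $|\Psi|$ and the atoms of these other particles. This gives $\av{\sum_{\rm leaves}V}\le2\av{\sum_{\rm atoms}V}+C\lambda\cT(P_0)$, and \eqref{local} follows.

For $r\le2$, sum \eqref{local} over squares of side $2r$ with bounded overlap, chosen so that every pair at distance at most $r$ lies in one of them. We get $\av{U_r}\lesssim(\rho^2+\lambda)L^2\lesssim\rho^2L^2$. For $r>2$, Cauchy--Schwarz on a grid of side about $1$ gives $U_r\lesssim U_2+N$.
\end{proof}

\subsection{The average field}

In this subsection $s>0$, so $\rho\to\infty$. The letter $r$ runs over the scales $2^{-i}L$, $i\ge0$, with $r\ge b^2$. There are $O(\lambda)$ of them.

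For $\xi\in r\Z^2\cap\Lambda$, let $\varphi_{r,\xi}$ be the bilinear hat function at $\xi$, and let $n_{r,\xi}$ be the number of particles in its support. Define
\[
K_r(x,x')=\sum_\xi\varphi_{r,\xi}(x')\kappa_r(x-\xi),\qquad V_{r,\xi}(x)=\kappa_r(x-\xi)-K_{2r}(x,\xi),
\]
with $K_{2L}=0$. Since $K_{2r}(x,\cdot)$ is piecewise bilinear on the finer grid,
\begin{equation}\label{multi}
K_R(x,x')=\sum_{r\ge R}\sum_\xi\varphi_{r,\xi}(x')V_{r,\xi}(x),\qquad|V_{r,\xi}(x)|\lesssim r^{-1}\bigl(1+|x-\xi|/r\bigr)^{-3}.
\end{equation}
The bound is the usual interpolation error. At the smallest scale, $|K_r(x,x')-\kappa(x-x')|\lesssim b$ for $|x-x'|\ge b$.

We measure the numbers
\[
c_{r,\xi}=\frac\alpha{\eps_r}\sum_k\varphi_{r,\xi}(x_k),\qquad\text{where}\quad\eps_r=\eps\bigl(1+\log_+(\ell/r)\bigr)^{-4},\quad\eps=\rho^{-1/2}.
\]
Note that $\eps_r\gtrsim\lambda^{-5}$. Choose uniformly Lipschitz functions $\chi_n$, $n\ge0$, supported in $[n,n+2]$, with $\sum_n\chi_n^2=1$ on $[0,\infty)$. For an array $\sigma=(\sigma_{r,\xi})$ of nonnegative integers, put
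\[
\chi_\sigma=\prod_{r,\xi}\chi_{\sigma_{r,\xi}}(c_{r,\xi}),\qquad p_\sigma\Gamma_\sigma=\chi_\sigma\Gamma\chi_\sigma,\qquad A_\sigma=\sum_{r,\xi}\eps_r\sigma_{r,\xi}V_{r,\xi},
\]
where $\tr\Gamma_\sigma=1$. We also write $\av\cdot$ for the joint expectation over $\sigma$ and the positions.

Almost surely $0\le c_{r,\xi}-\sigma_{r,\xi}\le2$. If $c_{r,\xi}\ge1$, then $n_{r,\xi}\ge\eps_r/\alpha\ge2$. Lemma~\ref{lem:U} therefore gives
\begin{equation}\label{sig}
\sum_\xi\av{\sigma_{r,\xi}}\le\sum_\xi\av{\sigma_{r,\xi}^2}\lesssim\frac{\alpha^2}{\eps_r^2}\,r^2\av{U_{3r}}\lesssim\frac{L^2}{r^2}\,\eps_r^{-2}\Bigl(\frac r\ell\Bigr)^4 .
\end{equation}

\begin{lemma}\label{lem:freeze}
We have $\sum_\sigma p_\sigma\cD^\out_{A_\sigma}(\Gamma_\sigma)\le\cD_\cA^\out(\Gamma)+o(\sE)$ and $\vartheta\sum_\sigma p_\sigma\cT_0(\Gamma_\sigma)\le1$.
\end{lemma}

\begin{proof}
\emph{Localization.} Only the factors with $c_{r,\xi}\ge1$ vary, so the IMS localization error is
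\[
\Bigl\langle\sum_\sigma|\nabla\chi_\sigma|^2\Bigr\rangle\lesssim\sum_{r,\xi}\frac{\alpha^2}{\eps_r^2r^2}\av{n_{r,\xi}\1(n_{r,\xi}\ge\eps_r/\alpha)}\lesssim\sum_r\frac{\alpha^3}{\eps_r^3}\av{U_{3r}}=o(\sE).
\]
In particular, the second claim holds.

\emph{Entropy.} The map $\Psi\mapsto(\chi_\sigma\Psi)_\sigma$ is an isometry and pinching increases entropy. Hence $S(\Gamma)\le\sum_\sigma p_\sigma S(\Gamma_\sigma)+S(p)$. A nonnegative integer variable of mean $x$ has entropy at most $(1+x)\log(1+x)-x\log x\lesssim\min(x^{3/4},x^{1/4})$. By subadditivity, Jensen's inequality and \eqref{sig},
\[
S(p)\lesssim\frac{L^2}{\ell^2}\Bigl(\sum_{r\le\ell}\eps_r^{-3/2}\frac r\ell+\sum_{r>\ell}\eps^{-1/2}\frac\ell r\Bigr)\lesssim\eps^{-3/2}\alpha\rho L^2=o(\sE).
\]
So far we have $\sum_\sigma p_\sigma\cD^\out_\cA(\Gamma_\sigma)\le\cD_\cA^\out(\Gamma)+o(\sE)$.

\emph{The residual field.} Outside the holes, \eqref{multi} gives
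\[
\cA_j-A_\sigma(x_j)=\sum_ra_{r,j}+O(N_*b),\qquad a_{r,j}=\sum_\xi d^j_{r,\xi}V_{r,\xi}(x_j),
\]
where $d^j_{r,\xi}=\alpha\sum_{k\ne j}\varphi_{r,\xi}(x_k)-\eps_r\sigma_{r,\xi}$. Let $n^j_{r,\xi}$ count the particles other than $j$ in the support of $\varphi_{r,\xi}$. Then
\[
|d^j_{r,\xi}|\le\min\bigl(3\eps_r,\,2\alpha n^j_{r,\xi}\bigr),
\]
because $\sigma_{r,\xi}\ge1$ implies $\eps_r\sigma_{r,\xi}\le\alpha n_{r,\xi}\le2\alpha n^j_{r,\xi}$. For $r\le\ell$ we use $|d|^2\le6\eps_r\alpha n^j$ and $\sum_\xi|V_{r,\xi}|\lesssim1/r$ to obtain
\[
\Bigl\langle\sum_j|a_{r,j}|^2\Bigr\rangle\lesssim\eps_r\alpha\Bigl\langle\sum_{j\ne k}\frac{r^{-2}}{(1+|x_j-x_k|/r)^3}\Bigr\rangle\lesssim\eps_r\alpha\sum_{i\ge0}2^{-i}\av{U_{2^ir}}\lesssim\eps_r\sE .
\]
For $r>\ell$, the bound $|d|\le3\eps$ shows that the same quantity is $\lesssim\eps^2(\ell/r)^2\sE$. Summing the square roots over $r$, we find that the residual field has squared norm $\lesssim\eps\sE=o(\sE)$. Apply Lemma~\ref{lem:lip} for $\cD^\out$ to each $\Gamma_\sigma$, and average by Minkowski's inequality.
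\end{proof}

Call $\sigma$ \emph{good} if $\sigma_{r,\xi}=0$ for all $r\le\alpha^3$. By \eqref{sig}, this has probability $1-O(\alpha)$. For good $\sigma$ we have $\|A_\sigma\|_\infty\lesssim\alpha^{-2}N_*$, so $\|A_\sigma\|_\infty\le\alpha^{-23}$.

We also compare $A_\sigma$ with the field of the smeared particles. Fix a scale $R\approx\sqrt\eps\,\ell$ and write
\begin{equation}\label{field}
A_\sigma=\alpha\sum_kK_R(\cdot,x_k)+E_\sigma .\qquad\text{Then}\quad\Bigl\langle\int_\Lambda|E_\sigma|^2\Bigr\rangle\lesssim\eps\,\frac{L^2}{\ell^2}.
\end{equation}
Indeed, the scales $r\ge R$ contribute $O(\eps/R)$ pointwise. A scale $r<R$ contributes $\sum_\xi\eps_r\sigma_{r,\xi}V_{r,\xi}$, whose mean squared $L^2$ norm is $\lesssim\eps_r^2\sum_\xi\av{\sigma_{r,\xi}^2}\lesssim(r/\ell)^2L^2/\ell^2$.

\subsection{The quasi-condensate}

If $s>0$, let $(\sigma,X)$ be the outcome and the particle configuration, conditioned on $\sigma$ being good, and let $A=A_\sigma$. If $s=0$, let $\sigma$ be trivial, let $X$ be the configuration in $\Gamma$, and let $A=0$. We write $\E$ for the expectation. For nonnegative functions, $\E\le(1+o(1))\av\cdot$.

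\begin{lemma}\label{lem:cond}
On an extension of this probability space there are fields $u=Y+Z$ with the following properties. Given $\sigma$, the field $Y$ is Gaussian with covariance $\gamma_A$. If $\Sigma$ denotes the entropy of the law of $X$ given $(\sigma,u)$, relative to the Poisson process of intensity $|u|^2$, then
\begin{equation}\label{cond1}
\E\bigl[\|D_AZ\|_2^2+\Sigma+\log\Xi_0-\log\Xi_A\bigr]\lesssim\sE .
\end{equation}
Moreover,
\begin{equation}\label{cond2}
\1(s>0)\,\E\|D_AZ\|_2^2+2\pi\alpha\,\E W\le\cD+o(\sE).
\end{equation}
\end{lemma}

\begin{proof}
Let $P_\gamma$ be the point process of Lemma~\ref{lem:cox}. Suppose first that $s=0$, and let $\nu$ be the law of $X$. For bounded $g(X)$, Lemma~\ref{lem:dia} and the Golden--Thompson inequality give $\av g\le\cD+\log\int e^g\,dP_{\gamma_0}$. Hence $S(\nu|P_{\gamma_0})\le\cD$. Since $\gamma_0^{-1}\ge H_0$, Lemma~\ref{lem:cox} gives \eqref{cond1}. The bound \eqref{cond2} follows from Lemma~\ref{lem:W} and \eqref{split}.

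Now let $s>0$, let $\sigma$ be good, and let $\nu_\sigma$ be the position law of $\Gamma_\sigma$. We use the notation of Lemma~\ref{lem:thin}. The holes are $(A,\vartheta)$-thin, and $\cT_A^\inn\le2\cT_0+2\|A\|_\infty^2N_*$. Therefore
\begin{align*}
\cD^\out_A(\Gamma_\sigma)+2\vartheta\cT_0(\Gamma_\sigma)+C&\ge\tr\bigl[\Gamma_\sigma\,\mathrm d\Gamma(h(H_A)+m)\bigr]-S(\Gamma_\sigma)+\log\Xi_0+1\\
&\ge S(\nu_\sigma|P_{\gamma_A^h})+\log\Xi_0-\log\Xi_A .
\end{align*}
The last step uses Lemma~\ref{lem:thin}(iii) and the monotonicity of relative entropy under measurement. Note that $\Xi_A\le\Xi_0$.

Lemma~\ref{lem:cox} gives $u=Y^h+Z^h$, where $Y^h$ has covariance $\gamma_A^h$, and we have $(\gamma_A^h)^{-1}\ge(1-\vartheta)H_A$. Write $Y^h=Y+Y'$ with independent Gaussian fields of covariances $\gamma_A$ and $\gamma_A^h-\gamma_A$, and put $Z=Z^h+Y'$. By Lemma~\ref{lem:thin}(iii), $\E\|D_AY'\|_2^2\le1$. Sum over the good $\sigma$, using $\cD^\out\ge0$ for the others. By Lemma~\ref{lem:freeze}, the left side of \eqref{cond1} is at most $\cD_\cA^\out(\Gamma)+o(\sE)$. Both claims now follow from \eqref{split} and Lemma~\ref{lem:W}.
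\end{proof}

\subsection{The final bound}

\begin{proof}[Proof of Theorem~\ref{thm}]
By Proposition~\ref{prop:up} and \eqref{apriori}, it remains to show that $\liminf\cD/\sE\ge\cF(s)$.

Fix $M$; constants may now depend on it. Take the cells $C=x_C+\ell Q_M$ of a grid that lie at distance at least $1/\alpha$ from $\partial\Lambda$. There are $(1+o(1))L^2/(M\ell)^2$ of them. Pick one uniformly and independently, and define on $Q_M$
\[
(y,z)=\rho^{-1/2}(Y,Z)(x_C+\ell\,\cdot),\qquad a=\ell A(x_C+\ell\,\cdot),\qquad\mu=\alpha\sum_k\delta_{(x_k-x_C)/\ell}.
\]
Let $\mathcal P$ be the projection onto the orthogonal complement of the gradients in $L^2(Q_M)$. We make the gauge transformation of $(y,z,a)$ that replaces $a$ by $\mathcal Pa$. It depends only on $\sigma$ and $C$, so $y$ remains conditionally Gaussian.

\emph{Step 1: from points to intensities.} We use the entropy inequality
\[
\E[G(X)\,|\,\sigma,u]\le\Sigma+\log\E_{\rm Poisson}\,e^{G}.
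\]
The choice $G=-N$ gives $\E\|u\|_2^2\lesssim\rho L^2$, and hence $\E\|Z\|_2^2\lesssim\rho L^2$. Together with \eqref{cond1},
\begin{equation}\label{zb}
\E\int_{Q_M}\bigl(|D_az|^2+|z|^2\bigr)\lesssim1 .
\end{equation}
Next let $|g|\le1$ on $Q_M$, with rescaled copies $g_C$, and take $G=\sqrt\alpha\sum_C|\sum_kg_C(x_k)-\int g_C|u|^2|$. Its Poisson exponential moment is at most $2^{\#\text{cells}}e^{\alpha\|u\|_2^2}$, so $\E G\lesssim\sE$. This means that
\begin{equation}\label{lin}
\E\Bigl|\int_{Q_M}g\,d\mu-\int_{Q_M}g|y+z|^2\Bigr|\lesssim\sqrt\alpha\,\rho\to0 .
\end{equation}

Relative entropy with respect to a Poisson process is superadditive over the squares $Q$. By Pinsker's inequality, replacing the conditional law of $X$ by the Poisson law changes $\E W$ by at most $Cb_1^{-2}(L^2b_2^{-2}\,\E\Sigma)^{1/2}=o(L^2)$. Computing the Poisson probability of $E_Q$, we get
\begin{equation}\label{Wv}
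\E W\ge\E\int_\Lambda v^4-o(L^2),\qquad v=b_1^{-1}\Bigl(\int_{q^\circ}|u|^2\Bigr)^{1/2}e^{-\frac14\int_Q|u|^2}\quad\text{on }q\subset Q .
\end{equation}
By \eqref{cond1} and $\tr H_A\gamma_A\lesssim L^2$, we have $\E\int|\nabla|u||^2\lesssim L^2$. Also $\rho b_2^2\to0$ and $|q^\circ|/|q|\to1$. Poincar\'e's inequality on the squares $q$ then shows that $\tilde v=\rho^{-1/2}v(x_C+\ell\,\cdot)$ satisfies
\begin{equation}\label{vconv}
\tilde v-|y+z|\to0\quad\text{in measure, jointly in the randomness and the point of }Q_M .
\end{equation}

\emph{Step 2: the thermal cloud.} By diamagnetism, the conditional covariance of $y$ is bounded in modulus by the rescaled kernel of $\gamma_0/\rho$. The image charges in that kernel are negligible, because the cells are far from $\partial\Lambda$ compared with $m^{-1/2}$. On the diagonal it therefore tends to $t$. At a fixed rescaled distance $d>0$ it is, up to $o(1)$,
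\[
\frac1\rho\sum_k\frac{e^{-km-d^2\ell^2/4k}}{4\pi k}\le\frac{C_d}\rho\log\Bigl(1+\frac{\alpha\rho}m\Bigr)\to0 .
\]
Here we use $m\ge\alpha$ when $\rho$ is large, and $m\gtrsim1$ when $\rho$ is bounded.

When $s>0$, we must check that the magnetic field does not lower the variance. Every difference $\tr e^{-kH_0}-\tr e^{-kH_A}$ is nonnegative. With $k_0=1/(\alpha\rho^2)$, the bound \eqref{cond1} gives
\[
\E\tr(\gamma_0-\gamma_A)\le k_0\,\E\log\frac{\Xi_0}{\Xi_A}+\sum_{k>k_0}e^{-k\alpha}\tr e^{-kH_0}\lesssim L^2\log\rho=o(\rho L^2).
\]
So in both cases the conditional variance of $y$ tends to $t$ in measure. Let $y_t$ be a circular complex Gaussian variable of variance $t$. By Wick's rule, for every monomial $P$ and bounded $g$,
\begin{equation}\label{wick}
\int_{Q_M}g\,P(y,\bar y)\to\E P(y_t,\bar y_t)\int_{Q_M}g\quad\text{in mean square}.
\end{equation}
Furthermore, $\E\|y\|_p^p$ is bounded for every $p<\infty$.

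\emph{Step 3: compactness.} If $s>0$, then \eqref{field} gives $a=\mathcal P\bA[\varrho]+e$ with $\E\|e\|_2^2\to0$, where
\[
\varrho=\frac1\rho\sum_{k,\xi}\varphi_{R,\xi}(x_k)\,\delta_R(x_C+\ell\,\cdot-\xi).
\]
Lemma~\ref{lem:U} bounds $\E\|\varrho\|_2^2$, and $\bA$ is compact on $L^2(Q_M)$. Hence $a$ is tight in $L^2$. This is trivial if $s=0$.

By \eqref{zb}, $|z|$ is bounded in probability in $H^1$, and so in $L^8$. Then $\nabla z=iD_az-iaz$ is bounded in probability in $L^{4/3}$, and $z$ is tight in $L^4$. Along a subsequence that realizes $\liminf\cD/\sE$, the pair $(z,a)$ converges in law in $L^4\times L^2$ to some $(z_*,a_*)$.

A compact subset of $L^4$ is covered by finitely many small balls with bounded centres. We may therefore use \eqref{wick} with $g$ multiplied by monomials in $z$ and $\bar z$. This gives, in probability,
\begin{equation}\label{lln}
\int g\bigl(|y+z|^2-t-|z|^2\bigr)\to0,\qquad\int\bigl(|y+z|^4-|z|^4-4t|z|^2-2t^2\bigr)\to0 .
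\end{equation}
Since $y+z$ is bounded in $L^8$ in probability, \eqref{vconv} gives $\int(|y+z|^4-\tilde v^4)_+\to0$ in probability. The functional $\|D_az\|_2^2$ is lower semicontinuous on $L^4\times L^2$. Combining \eqref{cond2}, \eqref{Wv}, \eqref{lln} and Fatou's lemma, we arrive at
\begin{equation}\label{fatou}
\liminf\frac\cD\sE\ge M^{-2}\,\E\int_{Q_M}\Bigl[\1(s>0)|D_{a_*}z_*|^2+2\pi\bigl(|z_*|^4+4t|z_*|^2+2t^2\bigr)\Bigr].
\end{equation}
If $s=0$, the right side is at least $4\pi=\cF(0)$, and the proof is complete.

\emph{Step 4: flux and mass.} Let $s>0$ and $g\in C_c^\infty(Q_M)$. The density $\varrho$ arises from $\mu$ by moving mass a distance at most $3R/\ell\to0$. Hence \eqref{lin} and \eqref{lln} give $\int g\,(\curl a-2\pi(t+|z|^2))\to0$ in probability. Thus $\curl a_*=2\pi(t+|z_*|^2)$ almost surely. After a gauge transformation, $z_*\in H^1(Q_M)$ and the integral in \eqref{fatou} equals $\cE_{t,M}[z_*]$.

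By Lemma~\ref{lem:U} and Cauchy--Schwarz, the bad outcomes and the layer outside the cells carry $o(\rho L^2)$ particles on average. Hence $\E\mu(Q_M)\to M^2$. The same lemma bounds $\E\mu(Q_M)^2$, so $\mu(Q_M)$ is uniformly integrable. Now \eqref{lin} and \eqref{lln} with $g=1$ give $\E\|z_*\|_2^2=sM^2$.

By Lemma~\ref{lem:support}, the right side of \eqref{fatou} is at least $\cF(s)-\eta_M$. Let $M\to\infty$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Form domains and exclusion}\label{app:form}

The following crude Hardy inequality shows that the form norm of \eqref{form} controls the $H^1$ norm. In particular, the form is closed. For the whole plane, see \cite{LSo} and the appendix of \cite{ALG}.

\begin{lemma}\label{lem:hardy}
For $L\ge1$ and $j\ne k$, we have $\int|x_j-x_k|^{-2}|\Psi|^2\le CN\alpha^{-2}(\mathfrak q[\Psi]+\|\Psi\|^2)$.
\end{lemma}

\begin{proof}
Let $d$ be the distance from $x_k$ to $\partial\Lambda$ and to the particles other than $j$ and $k$. On $|x_j-x_k|<d$, use Lemma~\ref{lem:scat}. Elsewhere $|x_j-x_k|^{-2}\le2(|x_j-x_k|^2+d^2)^{-1}$. This is at most a sum of $N+2$ inverse-square singularities on subspaces of codimension three or four. For each of them, extend $|\Psi|$ by reflection in the variables involved, cut it off, and apply the ordinary Hardy inequality.
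\end{proof}

\begin{lemma}[Local exclusion {\cite[Theorem 2.1 and Section 4.1]{LSe}}]\label{lem:excl}
There is $c>0$ such that, for every square $P\subset\Lambda$ and every $\Psi$ in the form domain,
\[
\sum_j\int\1_P(x_j)\1(n_P\ge2)\,|(-i\nabla_j+\cA_j)\Psi|^2\ge\frac{c\alpha}{|P|}\int n_P(n_P-1)|\Psi|^2 .
\]
\end{lemma}

This is the bound $c\alpha n(n-1)$ for the Neumann energy of $n$ anyons in the unit square, after the particles outside $P$ are gauged away.

\subsection{Useful estimates}

\begin{lemma}[Diamagnetism {\cite{Si}}, {\cite[Chapters 2 and 4]{Ou}}]\label{lem:dia}
Let $w_j$ be measurable, permutation-covariant weights that are bounded above and away from zero. Let $G$ be a bounded symmetric function. Let $H(a)$ be the bosonic operator of the form $\sum_j\int w_j|(-i\nabla_j+a_j)\Psi|^2+\int G|\Psi|^2$, where $a$ is a gauge field. Then $|e^{-\tau H(a)}\Psi|\le e^{-\tau H(0)}|\Psi|$, and $\tr e^{-H(a)}\le\tr e^{-H(0)}$.
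\end{lemma}

The trace inequality follows from the first one by writing the trace as the squared Hilbert--Schmidt norm at $\tau=1/2$.

\begin{lemma}\label{lem:poin}
Let $P$ be a square of side $r$, and let $P'\subset P$ be a disk or square of diameter $r'$. For real $\psi\in H^1(P)$,
\[
\Bigl(\fint_P\psi^2\Bigr)^{1/2}\le\Bigl(\fint_{P'}\psi^2\Bigr)^{1/2}+C\sqrt{\log(2+r/r')}\,\|\nabla\psi\|_{L^2(P)} .
\]
\end{lemma}

\begin{proof}
If $x'$ is the centre of $P'$, the means of $\psi$ over $P$ and $P'$ differ by at most $C\int_P|\nabla\psi|/(r'+|x-x'|)$. Use Cauchy--Schwarz, and Poincar\'e's inequality on $P$.
\end{proof}

For $0<\vartheta\le1/48$, let $\Pi=\1(H_A\le\vartheta^{-2})$. Call $\Omega\subset\Lambda$ \emph{$(A,\vartheta)$-thin} if $\|\1_\Omega D_A\Pi\|\le\vartheta^2$. Put $h(\tau)=(1-\vartheta)\tau$ for $\tau\le\vartheta^{-2}$ and $h(\tau)=\vartheta\tau/2$ otherwise. Define $\gamma_A^h$ and $\Xi_A^h$ like $\gamma_A$ and $\Xi_A$, with $h(H_A)$ in place of $H_A$.

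\begin{lemma}[Thin sets]\label{lem:thin}
\emph{(i)} If $\Omega$ is $(A,\vartheta)$-thin, then
\[
\int_{\Omega^c}|D_A\psi|^2+\vartheta\int_\Omega|D_A\psi|^2\ge\langle\psi,(h(H_A)-2\vartheta^3)\psi\rangle .
\]
\emph{(ii)} There are absolute constants $c$ and $K_0$ with the following property. A set is $(0,\vartheta)$-thin if it has area at most $c\vartheta^{10}$ in every unit square. It is $(A,\vartheta)$-thin if its total area is at most $c\,\vartheta^{K_0}(L+\|A\|_\infty)^{-K_0}$.

\noindent\emph{(iii)} We have $\gamma_A\le\gamma_A^h$ and $(\gamma_A^h)^{-1}\ge(1-\vartheta)H_A$, and
\[
\log\Xi_A^h\le\log\Xi_A+C\vartheta L^2,\qquad\tr H_A(\gamma_A^h-\gamma_A)\le C\vartheta L^2/m .
\]
\end{lemma}

\begin{proof}
(i) The left side equals $\vartheta\|D_A\psi\|^2+(1-\vartheta)\|\1_{\Omega^c}D_A\psi\|^2$, and
\begin{align*}
\|\1_{\Omega^c}D_A\psi\|^2&\ge2\operatorname{Re}\langle\1_{\Omega^c}D_A\Pi\psi,D_A\psi\rangle-\|D_A\Pi\psi\|^2\\
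&\ge\|D_A\Pi\psi\|^2-2\vartheta^2\|\psi\|\|D_A\psi\|.
\end{align*}
The last product is at most $\frac\vartheta2\|D_A\psi\|^2+2\vartheta^3\|\psi\|^2$.

(ii) For $A=0$, the cosine expansion gives $\|\Pi\psi\|_{H^3}\lesssim\vartheta^{-3}\|\psi\|$. Use the embedding $H^2\subset L^\infty$ for $\nabla\Pi\psi$ on unit squares. For general $A$, a function $\psi=\Pi\psi$ solves
\[
-\operatorname{div}(\nabla\psi+iA\psi)=H_A\psi-A\cdot D_A\psi
\]
with the conormal boundary condition. Reflect it to a torus. The Sobolev and Calder\'on--Zygmund inequalities then bound $\|D_A\psi\|_4/\|\psi\|_2$ by a fixed power of $(L+\|A\|_\infty)/\vartheta$. Conclude with H\"older's inequality.

(iii) The first two claims follow from $h(\tau)\le\tau$ and $e^{h(\tau)}-1\ge(1-\vartheta)\tau$. By the mean value theorem, an eigenvalue $\tau\le\vartheta^{-2}$ contributes at most $C\vartheta e^{-\tau/8}$ to the difference of the logarithms, and at most $C\vartheta m^{-1}e^{-\tau/8}$ to the trace. A larger eigenvalue contributes at most $C\vartheta^2e^{-\vartheta\tau/4}$ to either. Sum these bounds using $\tr e^{-kH_A}\le\tr e^{-kH_0}\lesssim L^2/k$ for $k\le1$.
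\end{proof}

\begin{lemma}\label{lem:heat}
Let $A=\kappa*B/2\pi$ be $C^1$, with $B$ bounded and compactly supported. The Dirichlet operator satisfies
\[
0\le\frac{L^2}{4\pi k}-\tr e^{-kH_A^D}\le CLk^{-1/2}+CL^2\|B\|_\infty^2k .
\]
\end{lemma}

\begin{proof}
For $A=0$ this is elementary. In general, the diagonal of the heat kernel is real. By the Feynman--Kac--It\^o formula, it lies below its value for $A=0$ by at most $(8\pi k)^{-1}\E(\oint A)^2$. The integral is taken along a Brownian loop of duration $k$ based at $x$.

Split $B$ at distance $\sqrt k$ from $x$. Subtract from $A$ the first-order Taylor polynomial at $x$ of the field generated by the outer part. This polynomial is free of curl and divergence, so $\oint A$ is unchanged. The remainder is divergence free, and at $x'$ it is bounded by $C\|B\|_\infty(\sqrt k+|x'-x|^2/\sqrt k)$. Each half of the loop, the second one reversed in time, has density at most $2$ with respect to Brownian motion. It\^o's isometry gives $\E(\oint A)^2\lesssim k^2\|B\|_\infty^2$.
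\end{proof}

A quasi-free Gibbs state with one-body density matrix $\gamma$ is the average of coherent states over a circular complex Gaussian amplitude of covariance $\gamma$. Its position law $P_\gamma$ is therefore the Poisson process whose intensity is the squared modulus of this amplitude \cite{Mac}.

\begin{lemma}\label{lem:cox}
If $S(\nu|P_\gamma)<\infty$, then there is a coupling of $X\sim\nu$ with fields $u=Y+Z$, where $Y$ is Gaussian with covariance $\gamma$, such that
\[
\E\langle Z,\gamma^{-1}Z\rangle+\E\,S\bigl(\mathrm{Law}(X|u)\,\big|\,\mathrm{Poisson}(|u|^2)\bigr)\le S(\nu|P_\gamma).
\]
\end{lemma}

\begin{proof}
Multiply the joint law of the Gaussian amplitude and the points by $(d\nu/dP_\gamma)(X)$, and let $(u,X)$ have the resulting law. Its relative entropy is $S(\nu|P_\gamma)$. By the chain rule, this is the second term on the left plus the entropy $S_1$ of the law of $u$ relative to the Gaussian. Talagrand's inequality \cite{Ta}, in the infinite-dimensional form of \cite{FU}, gives a coupling with $\E\langle u-Y,\gamma^{-1}(u-Y)\rangle\le S_1$. The usual factor $2$ is absent because the Cameron--Martin norm squared of a complex field is $2\langle Z,\gamma^{-1}Z\rangle$.
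\end{proof}

\subsection{The Chern--Simons--Schr\"odinger model with a thermal cloud}

By gauge invariance, we may replace $\bA[t+|u|^2]$ in \eqref{css} by any field $A$ with $\curl A=2\pi(t+|u|^2)$ in $Q_M$. The next lemma compares Neumann and Dirichlet conditions. For a functional without background, such a comparison was proved in \cite{CLR}.

\begin{lemma}\label{lem:support}
Let $0<s<1$ and $t=1-s$. There are $\mu_*\in\R$ and $\eta_M\to0$ such that, for all $u\in H^1(Q_M)$,
\[
M^{-2}\cE_{t,M}[u]\ge\cF(s)+\mu_*\bigl(M^{-2}\|u\|_2^2-s\bigr)-\eta_M .
\]
\end{lemma}

\begin{proof}
The function $e_t$ is finite and convex. Indeed, fill a large square with copies of two Dirichlet competitors in given proportions. Their fields decouple after a gauge transformation in each copy, and the total mass is corrected by a factor tending to $1$. Let $\mu_*$ be the slope of a supporting line at $s$. The claim then holds on $H_0^1$ with $\eta_M=0$.

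Since $\cE_{t,M}[u]\ge2\pi\|u\|_4^4$, the claim is also true when $\cE_{t,M}[u]\ge K_1M^2$, for a suitable $K_1$. Suppose the contrary, let $A=\bA[t+|u|^2]$, fix $\delta>0$, and put $w=M^{-1/2}$. Within distance $\delta M$ of each vertical side there is a vertical strip of width $w$ on which
\[
\int\bigl(|D_Au|^2+|u|^2\bigr)\le C_\delta Mw .
\]
Let $\chi(x_1)$ equal $1$ between the strips, vanish outside them, and be linear across them. Put
\[
\tilde u=\chi u,\qquad\tilde A=A-(0,g),\qquad g(x)=2\pi\int_{M/2}^{x_1}(1-\chi^2)|u|^2\,dx_1' .
\]
Then $\curl\tilde A=2\pi(t+|\tilde u|^2)$, and $g=0$ between the strips. On the strips, the one-dimensional Sobolev inequality in $x_2$ gives $|g|\le C_\delta Mw$. The kinetic energy therefore increases by at most $C_\delta(Mw+M/w+(Mw)^3)\le C_\delta M^{3/2}$. The remaining terms decrease. By Cauchy--Schwarz, the mass changes by at most $C\sqrt\delta M^2$.

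Repeat this at the horizontal sides. We obtain a Dirichlet competitor, and the claim with error $C_\delta M^{-1/2}+C\sqrt\delta$. Let $\delta\to0$ slowly with $M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:F}]
Let $u\in H_0^1(Q_M)$ have mean density $s$. By \eqref{pauli}, its kinetic energy is at least $2\pi\int(t+|u|^2)|u|^2$. Jensen's inequality then gives
\[
M^{-2}\cE_{t,M}[u]\ge2\pi(2s^2+5ts+2t^2)=4\pi+2\pi s(1-s).
\]
For $s=0$, equality holds with $u=0$.

For the upper bound with $s>0$, take $A_0=(-2\pi x_2,0)$ and the lowest Landau level function
\[
u_0=c\sum_{n\in\Z}e^{2\pi inx_1-\pi(x_2-n)^2}.
\]
Its modulus is $\Z^2$-periodic. Choose $c$ so that $|u_0|^2$ has mean $1$; then $|D_{A_0}u_0|^2$ has mean $2\pi$. Let $A_1$ be a smooth periodic field with $\curl A_1=2\pi(|u_0|^2-1)$. The pair $u=\sqrt s\,u_0$, $A=A_0+sA_1$ satisfies $\curl A=2\pi(t+|u|^2)$. Its energy per unit area is
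\[
2\pi s+2\pi(4ts+2t^2)+O(s^2)=4\pi+2\pi s+O(s^2).
\]
Apply Lemma~\ref{lem:support} on $Q_M$ with integer $M\to\infty$.
\end{proof}

\end{document}
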